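\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Coker}{Coker}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\renewcommand{\O}{\mathcal O}
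\newcommand{\hh}{\mathfrak h}\newcommand{\m}{\mathfrak m}\newcommand{\f}{\mathfrak f}
\newcommand{\JJ}{\mathfrak J}\newcommand{\LL}{\mathcal L}\newcommand{\NN}{\mathcal N}
\newcommand{\bp}{\bar\psi}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Sharifi's isomorphism over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $F\neq\Q$ be totally real, and let $Y$ be the $p$-primary $\chi$-component of $K_2$ for a totally even character $\chi$ of $F$. Under a genericity assumption on $\chi$, we determine the Eisenstein part of the weight two forms on a quaternion algebra over $F$ that is split at all finite places. If $F$ is real quadratic, the quotient by the Eisenstein ideal is isomorphic to $Y$, as in Sharifi's conjecture over $\Q$. In degree $2m$ it is $\Sym^mY$. In degree $2m+1$, the Eisenstein quotient of the cohomology of the Shimura curve is an explicit extension of $\Sym^mY$ by $\Sym^{m+1}Y$. This gives exact multiplicities of Eisenstein maximal ideals in terms of class groups. No class group is assumed to be trivial or cyclic.
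\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Over $\Q$, reducing the cohomology of a modular curve modulo an Eisenstein ideal exposes the $K$-groups of cyclotomic fields. We establish the corresponding structure theorem over the other totally real fields.

\subsection{Motivations}
For $N$ prime and $p\ge5$ dividing $N-1$, Mazur \cite{Maz} showed that the Eisenstein quotient of $H^1(X_0(N),\Z_p)$ is the direct sum of two cyclic Galois modules. Wang \cite{Wa} examines the next layer of the Eisenstein filtration, where a quotient of $K_2(\Z[\zeta_N])$ appears. He relates this layer to Sharifi's conjecture for $X_1(N)$. That conjecture \cite{Sh1,Sh2} concerns two maps
\[
\varpi:H_1(X_1(N),\Z_p)^+/I\longrightarrow (K_2(\Z[\zeta_N])\otimes\Z_p)^+,\qquad \Upsilon\ \text{in the opposite direction},
\]
and predicts that they are inverse isomorphisms. Thus a space of automorphic forms should recover the structure of $K_2$, whereas the main conjecture recovers its order. Fukaya and Kato \cite{FK} proved the conjecture under additional hypotheses. Ohta \cite{Oh} proved that $\Upsilon$ is an isomorphism in suitable non-exceptional eigenspaces.

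What happens over other base fields? Fukaya, Kato and Sharifi \cite{FKS} discuss function fields and imaginary quadratic fields. For the latter, an Eisenstein map on homology is constructed in \cite{LSSW}. For totally real fields, Shih \cite{Shi} computes congruence modules as a first step toward a generalization. We know of no isomorphism theorem of this kind in the literature over a number field other than $\Q$.

\subsection{Results and their relation to the work of Sharifi, Ohta and Manning}
Let $F$ be totally real of degree $n\ge2$. Write $n=2m+e$ with $e\in\{0,1\}$. Let $\O$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\lambda$ and residue field $\F$. Let $\kappa$ be the $p$-adic cyclotomic character and $\omega$ its reduction. Fix a totally even character $\chi:G_F\to\O^\times$ of finite order and conductor $\f$. Put $\psi=\chi\kappa$, and let $S$ be the set of primes dividing $\f p$. A bar on a character denotes reduction modulo $\lambda$. We assume the following throughout.

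\begin{Ass}\label{ass}
\leavevmode
\begin{enumerate}
\item $[F(\zeta_p):F]>2$.
\item $\bar\chi$ is nontrivial on $G_{F(\zeta_p)}$, and $\bp^2\ne1$.
\item For each $v\in S$, both $\bar\chi$ and $\bp$ are nontrivial on the decomposition group $G_v$.
\end{enumerate}
\end{Ass}

For example, this holds if $p\geq5$ is prime to $\f$, to the discriminant of $F$ and to the order of $\chi$, and $\chi(v)\ne1$ for all $v\mid p$. Characters that are ramified at $p$, or have order divisible by $p$, are also allowed.

The arithmetic object is the finite $\O$-module
\[
Y=H^2(G_S,\O(\chi\kappa^2))\cong\bigl(K_2(\mathfrak o_L)\otimes\O(\chi)\bigr)_{\Gal(L/F)},
\]
where $L$ is the field cut out by $\chi$. The isomorphism follows from Tate's theorem \cite{Tat} and codescent; the tame symbols at $S$ do not contribute, by (3). Fix a complex conjugation $\iota$. By Poitou--Tate duality, for a finite $\O$-module $W$,
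\begin{equation}\label{univ}
\Hom(Y,W)=\ker\Bigl(H^1(G_S,W(\psi^{-1}))\to\bigoplus_{v\in S}H^1(G_v,W(\psi^{-1}))\Bigr).
\end{equation}
Let $u:G_S\to Y(\psi^{-1})$ be the unique cocycle with $u(\iota)=0$ that represents the identity of $Y$. Put $h=\dim_\F Y/\lambda Y$. By \eqref{univ} and (3), $h$ is the multiplicity of $\bp^{-1}$ in $\Cl(F(\bp))\otimes\F$, where $F(\bp)$ is the CM field cut out by $\bp$.

Let $D$ be a quaternion algebra over $F$ that is split at all finite places and at exactly $e$ real places. At level $\f$ it defines a finite set if $e=0$, and a Shimura curve if $e=1$. Let $H$ be the degree $e$ cohomology of this space, with coefficients in $\O$ and nebentypus $\chi$, localized at $\m=(\lambda,I)$. Here $I$ is the Eisenstein ideal, generated by
\[
T_v-1-\chi(v)Nv\quad(v\nmid\f),\qquad U_v-1\quad(v\mid\f).
\]
For $e=0$, $H$ is a summand of a Brandt module. Our first result is the exact analogue of the bijectivity of Sharifi's map.

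\begin{thm}\label{A}
If $F$ is real quadratic, there is an isomorphism $\Upsilon:Y\xrightarrow{\sim}H/IH$, canonical up to $\O^\times$.
\end{thm}

In every degree we determine $H$ itself. Let $\hh$ be the Hecke algebra acting on $H$, and let $K=\hh[1/p]$. Write the associated Galois representation as $\rho=\mat abcd:G_S\to\GL_2(K)$ with $\rho(\iota)=\diag(1,-1)$. Let $B\subset K$ be the $\hh$-module spanned by the values of $b$, and let $B^i$ be its $i$-th power as a fractional ideal.

\begin{thm}\label{B}
We have $H\neq0$ if and only if $Y\ne0$. Moreover:
\begin{enumerate}
\item If $n=2m$, then $H\cong B^m$ as $\hh$-modules, and $H/IH\cong\Sym^mY$.
\item If $n=2m+1$, then $H$ is isomorphic as an $\hh[G_S]$-module to the lattice $B^{m+1}\oplus B^m\subset K^2$. There is an isomorphism
\[
H/IH\cong\Sym^{m+1}Y\oplus\Sym^mY,
\]
under which $g\in G_S$ acts by $(x,y)\mapsto\bigl(x+\psi(g)u(g)\cdot y,\ \psi(g)y\bigr)$.
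\end{enumerate}
The isomorphisms for $H$ are unique up to $\hh^\times$. Those for $H/IH$ are induced by them.
\end{thm}

\begin{cor}\label{C}
The multiplicity of the Eisenstein maximal ideal is
\[
\dim_\F H/\m H=\begin{cases}\binom{h+m-1}{m}&\text{if }n=2m,\\[4pt]
\binom{h+m}{m+1}+\binom{h+m-1}{m}&\text{if }n=2m+1.\end{cases}
\]
\end{cor}

\begin{cor}\label{D}
We have $\Hom_\O(\hh,\O)\cong B^n$ and $\#(\hh/I)=\#Y$. If $n$ is even, the theta series attached to pairs of elements of $H$ span the $\m$-part of the $\O$-module of Hilbert cusp forms of weight two, level $\f$ and nebentypus $\chi$.
\end{cor}

The proof is by Taylor--Wiles patching \cite{TW,Di}. At an Eisenstein ideal, the usual auxiliary primes do not remove the obstructions attached to the entries $b$ and $c$. We choose them so that these obstructions are given by \emph{generic} matrices. The patched Hecke algebra then has an explicit resolution of singularities, and its canonical module is the $n$-th power of the patched version of $B$. Self-duality forces the patched Brandt module to be the square root.

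\begin{remarks}
\leavevmode
\begin{enumerate}
\item Identifying a patched module from self-duality and a divisor class group is an idea of Manning \cite{Man}. There the residual representation is irreducible and the singularities come from local deformation rings. Here they come from global class groups.
\item The treatment of $B$ in Section 3 follows Wiles \cite{W2}, Bella\"iche--Chenevier \cite{BC} and Wake--Wang-Erickson \cite{WWE}. The resolution in Section 5 is an instance of Kempf's technique \cite{We}. For patching in residually reducible modularity lifting, see \cite{SW,DT}. The conjectures of \cite{Zh,EGH}, which express cohomology through the dualizing sheaf of a stack of Galois representations, suggested the shape of the answer.
\item We do not construct an explicit inverse of $\Upsilon$ in terms of units, analogous to $\varpi$. Also, Assumption \ref{ass} excludes the trivial character, so we make no claim about the invariants of \cite{Wa}.
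\end{enumerate}
\end{remarks}

Section 2 collects the automorphic input, and Section 3 relates the Hecke algebra to Galois cohomology. Section 4 chooses the auxiliary primes. Section 5 studies the generic ring, and Section 6 proves the results above.

\begin{nota}
For a set $\Sigma$ of primes, $G_\Sigma$ is the Galois group of the maximal extension of $F$ unramified outside $\Sigma$ and infinity. We write $\A_f$ for the finite adeles of $F$ and $k_v$ for the residue field at $v$. Under class field theory, uniformizers correspond to arithmetic Frobenius elements. Symmetric powers of $Y$ are taken over $\O$. Assumption \ref{ass} implies $p\ge5$ and $\bp\ne\omega^{\pm1}$.
\end{nota}

\section{Results on quaternionic forms}

\begin{defn}
A finite set $Q$ of primes outside $S$ is \emph{admissible of level $\nu\geq1$} if $Nv\equiv1\bmod p^\nu$ and $\bp(\Frob_v)\ne1$ for all $v\in Q$. Let $\Delta_Q$ be the product over $v\in Q$ of the quotients of $k_v^\times$ of order $p^\nu$.
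\end{defn}

Identify $(D\otimes\A_f)^\times$ with $\GL_2(\A_f)$. Let $U_0(Q)\subset\GL_2(\hat{\mathfrak o}_F)$ consist of the matrices $(g_{ij})$ with $g_{21}\equiv0$ modulo $\f\prod_{v\in Q}v$. Let $U_1(Q)$ be the kernel of $g_{11}/g_{22}:U_0(Q)\to\Delta_Q$. The character $\chi$ of $\A_f^\times/F^\times$ extends to $\A_f^\times U_0(Q)$ by $g\mapsto\prod_{v\mid\f}\chi_v(g_{22})$. It defines a rank one local system $\O_\chi$ on the compact orbifolds
\[
X_i(Q)=(D^\times/F^\times)\backslash\bigl(\mathcal H\times\GL_2(\A_f)/\A_f^\times U_i(Q)\bigr),\qquad i=0,1.
\]
Here $\mathcal H$ is a point if $e=0$, and is $\mathbb C\smallsetminus\mathbb R$ if $e=1$. The stabilizers have order prime to $p$, because an element of order $p$ in $D^\times/F^\times$ would force $\zeta_p+\zeta_p^{-1}\in F$.

\begin{defn}
Let $\m_Q$ be the Hecke ideal generated by $\lambda$, by $U_v-1$ for $v\mid\f$ and for $v\in Q$, and by $T_v-1-\chi(v)Nv$ for all other $v$. Put
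\[
H_Q=H^e(X_1(Q),\O_\chi)_{\m_Q}.
\]
Let $\hh_Q\subset\End_\O(H_Q)$ be the $\O$-algebra generated by the $T_v$ with $v\notin S\cup Q$, and let $K_Q=\hh_Q[1/p]$. We omit $Q$ from the notation when it is empty.
\end{defn}

Lemma \ref{local} will show that $\hh_Q$ contains the remaining Hecke operators.

A Hilbert cuspidal representation $\pi$ of parallel weight two and central character $\chi$ has an irreducible Galois representation $\rho_\pi$ with determinant $\psi$. It is compatible with the local Langlands correspondence away from $p$ \cite{Ca,Tay}. If $\pi$ is ordinary and $v\mid p$, then $\rho_\pi|_{G_v}$ has an unramified rank one quotient, on which $\Frob_v$ acts by the unit eigenvalue \cite[Theorem 2]{W1}. For $e=1$, we use the canonical model of the curve and twist its cohomology by a fixed character, so that $\pi$ contributes copies of $\rho_\pi$ \cite{Ca}.

\begin{lemma}\label{char0}
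The algebra $K_Q$ is a product of fields, and $H_Q[1/p]$ is free over it of rank $2^e$. If $\pi$ contributes to $H_Q$ and $v\in S\cup Q$, then $\rho_\pi|_{G_v}$ has a quotient character $\eta_v$ with trivial reduction, such that:
\begin{enumerate}
\item For $v\in S$, $\eta_v$ is unramified. The value $\eta_v(\Frob_v)$ is $U_v$ if $v\mid\f$, and is the unit root of $X^2-T_vX+\chi(v)Nv$ otherwise.
\item For $v\in Q$, $\pi_v$ is a principal series, and $U_v$ and $k_v^\times$ act through $\eta_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
A class factoring through the reduced norm has eigenvalues $(1+Nv)\xi(v)$ for a character $\xi$. Since $\bp\ne\omega^{\pm1}$, such classes disappear on localization. By Jacquet--Langlands, only Hilbert cuspidal representations remain. They are ordinary, by the definition of $\m_Q$.

For $v\mid\f$, the conductor of $\pi_v$ equals that of $\chi_v$. Hence $\pi_v$ is a principal series with one unramified character, and it contributes its new line. This proves (1).

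For $v\in Q$, a special representation would give $\bp(\Frob_v)=Nv^{\pm1}=1$. So $\pi_v$ is a tame principal series. Its $U_1(Q)$-invariants are the sum of two lines, on which $U_v$ and $k_v^\times$ act through the two characters of $\rho_\pi|_{G_v}$. Exactly one line survives localization. This proves (2), and the first assertion follows from strong multiplicity one.
\end{proof}

\begin{prop}\label{free}
\leavevmode
\begin{enumerate}
\item $H_Q$ is finite free over $\O[\Delta_Q]$, and $H_Q\otimes_{\O[\Delta_Q]}\O\cong H$. This respects the $T_v$ for $v\notin S\cup Q$, and the Galois action if $e=1$.
\item $H_Q$ has a perfect $\O[\Delta_Q]$-bilinear pairing for which the Hecke operators are self-adjoint.
\end{enumerate}
\end{prop}

\begin{proof}
We check that the usual arguments apply at $\m_Q$.

(1) As the stabilizers have order prime to $p$, $R\Gamma(X_1(Q),\O_\chi)$ is a perfect complex over $\O[\Delta_Q]$. Its derived coinvariants are $R\Gamma(X_0(Q),\O_\chi)$. When $e=1$, the groups $H^0$ and $H^2$ of $\O_\chi/\lambda$ have eigenvalues $(1+Nv)\xi(v)$, so they vanish at $\m_Q$. Thus $H_Q$ is free, with coinvariants $H^e(X_0(Q),\O_\chi)_{\m_Q}$.

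Now remove the primes $v\in Q$ one at a time. At the lower level, let $\alpha\equiv1$ and $\beta\equiv\bp(\Frob_v)$ be the roots of $X^2-T_vX+\chi(v)Nv$ in the Hecke algebra. Pullback followed by $U_v-\beta$ lands in the part where $U_v\equiv1$. Its composite with the trace is
\[
Nv\,T_v-(Nv+1)\beta=Nv\,\alpha-\beta,
\]
which is a unit. So this map is split injective. The two ranks agree by Lemma \ref{char0}, so it is bijective.

(2) Poincar\'e duality pairs $\O_\chi$ with $\O_{\chi^{-1}}$. Identify their cohomology groups by the Atkin--Lehner element $w$ of level $\f\prod_{v\in Q}v$, followed by multiplication by $\chi^{-1}\circ\det$. For the resulting pairing $(\ ,\ )$, the adjoint of the double coset of $g$ is that of $\det(g)w^{-1}g^{-1}w$. Hence $T_v$, $U_v$ and $\Delta_Q$ are self-adjoint, and $(\ ,\ )$ is perfect on $H_Q$. The required pairing is $\sum_{\delta\in\Delta_Q}(x,\delta y)\delta^{-1}$.
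\end{proof}

\begin{prop}\label{exist}
If $Y\ne0$, then $H\ne0$.
\end{prop}

\begin{proof}
We may enlarge $\O$. Take a large integer $k\equiv2\bmod(p-1)$, and let $\chi_0$ be the Teichm\"uller lift of $\bar\chi$. Note that $\bar\chi\omega^k\neq1$. By the main conjecture \cite[Theorems 1.3 and 1.4]{W2}, the groups $H^2(G_S,\O(\chi_0\kappa^k))$ and $\O/L_S(\chi_0,1-k)$ have the same order. The first reduces modulo $\lambda$ to $Y/\lambda Y\ne0$. The Deligne--Ribet congruences \cite{DR} give $L_S(\chi,1-k)\equiv L_S(\chi_0,1-k)\bmod\lambda$. Since the Euler factors at $p$ are units, $\lambda$ divides $\ell=L(\chi,1-k)$.

Let $E_k$ be the normalized Eisenstein series of level $\f$ with eigenvalues $T_v=1+\chi(v)Nv^{k-1}$ and $U_v=1$. Its normalized constant terms are zero or unit multiples of $\ell$ \cite{DK}. We use two results on constant terms.
\begin{enumerate}
\item[(a)] For large $k$, every $\O$-valued system of constant terms of nebentypus $\chi$ at the $p$-unramified cusps comes from a form over $\O$ with that nebentypus \cite[Theorem 1]{Si}.
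\item[(b)] If the constant terms of a form vanish at these cusps, then its ordinary projection at the primes dividing both $\f$ and $p$ is cuspidal \cite[Theorem 5.1]{DK}.
\end{enumerate}
So there is a form $G$ over $\O$ such that the ordinary projection of $E_k-\ell G$ is cuspidal. This projection is congruent to $E_k$. The Deligne--Serre lemma gives an ordinary cuspidal eigenform with congruent eigenvalues.

That eigenform lies in a Hida family \cite[Theorem 3]{W1}. As $k\equiv2\bmod(p-1)$, the family has a member $\pi$ of weight two and nebentypus $\chi$. Its eigenvalues are still congruent to those of $E_k$, and its conductor away from $p$ divides $\f$. If $\pi_v$ were special for some $v\mid p$, then $\chi_v$ would be unramified and $\chi(v)=U_v^2\equiv1$. Assumption \ref{ass}(3) excludes this. So each such $\pi_v$ is a principal series with one unramified character. Thus $\pi$ has conductor $\f$ and contributes to $H$.
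\end{proof}

\section{Structure of the Galois representation modulo the reducibility ideal}
In this section $Q$ is an admissible set, possibly empty.

\subsection{Two matrices}
Let $\Gamma_Q$ be the maximal $p$-quotient of the ray class group of modulus $\prod_{v\in Q}v$. Put $\Lambda_Q=\O[\Gamma_Q]$. Let $\Theta:G_{S\cup Q}\to\Lambda_Q^\times$ be the tautological character, and put $\Psi=\psi\Theta^{-2}$.

We write $H^i$ for the cohomology of $G_{S\cup Q}$. We write $H^i_c$ for its cohomology with compact support at $S$, that is, the cohomology of the mapping fibre of restriction to the $G_v$ with $v\in S$. Similarly $H^i_{c'}$ has compact support at $Q$. For a finite module $W$ with Tate dual $W^*$, Poitou--Tate duality says that $H^i_c(W)$ is dual to $H^{3-i}_{c'}(W^*)$ \cite[Chapters 5 and 6]{Ne}.

The characters $\bp^{\pm1}$ and $\bp^{\pm1}\omega$ have no local cohomology at the primes of $Q$. So their groups $H^i$ and $H^i_c$ do not depend on $Q$, and $H^i_{c'}=H^i$ for them. Put $r=\dim H^2(\bp)$. The character $\bp\omega$ is totally even and nontrivial, while $\bp$ is totally odd. Duality and the Euler characteristic formula therefore give
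\[
\dim H^1_c(\bp^{-1})=\dim H^2_c(\bp^{-1})=h,\qquad \dim H^1(\bp)=r+n.
\]
In both cases the cohomology vanishes outside degrees $1$ and $2$.

The complexes $R\Gamma_c(\Lambda_Q(\Psi^{-1}))$ and $R\Gamma(\Lambda_Q(\Psi))$ are perfect, and their formation commutes with derived tensor product \cite[Chapter 4]{Ne}. Their minimal representatives are thus given by matrices with entries in the maximal ideal of $\Lambda_Q$:
\[
M_Q\ \text{of size }h\times h,\qquad M'_Q\ \text{of size }r\times(r+n).
\]
Functorially in finitely generated $\Lambda_Q$-modules $W$, we have
\begin{equation}\label{ker}
H^1_c(W(\Psi^{-1}))=\ker(M_Q:W^h\to W^h),\qquad H^1(W(\Psi))=\ker(M'_Q:W^{r+n}\to W^r).
\end{equation}
Let $M_Q(0)$ be the image of $M_Q$ under the augmentation $\Lambda_Q\to\O$. Comparing \eqref{ker} with \eqref{univ} gives
\begin{equation}\label{coker}
Y\cong\Coker\bigl({}^tM_Q(0)\bigr).
\end{equation}

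\subsection{The entries $a,b,c,d$}
Suppose $H_Q\ne0$. The odd representations $\rho_\pi$ assemble to a representation
\[
\rho_Q=\mat abcd:G_{S\cup Q}\to\GL_2(K_Q),\qquad\rho_Q(\iota)=\diag(1,-1).
\]
By Proposition \ref{free}, $\hh$ is a quotient of $\hh_Q$, so $K$ is a factor of $K_Q$. We choose $\rho_Q$ so that it projects to $\rho$.

\begin{nota}
Let $B_Q$ and $C_Q$ be the $\hh_Q$-spans of the values of $b$ and $c$. Put $J_Q=B_QC_Q$. Let $I_Q\subset\hh_Q$ be the ideal generated by the elements $\tr\rho_Q(g)-1-\psi(g)$.
\end{nota}

We have
\[
2a(g)=\tr\rho_Q(g)+\tr\rho_Q(\iota g),\qquad b(g)c(g')=a(gg')-a(g)a(g').
\]
Hence $a$ and $d$ take values in $\hh_Q$, $a\equiv1\bmod I_Q$, and $J_Q\subset I_Q$. Modulo $J_Q$, the entry $a$ is a character and $d=\psi a^{-1}$. It follows that
\begin{equation}\label{IQ}
I_Q=J_Q+\bigl(a(g)-1:g\in G_{S\cup Q}\bigr).
\end{equation}
The image of $\hh_Q[G_{S\cup Q}]$ under $\rho_Q$ is the finite $\hh_Q$-algebra $\mathcal E_Q=\mat{\hh_Q}{B_Q}{C_Q}{\hh_Q}$. Since each $\rho_\pi$ is irreducible,
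\begin{equation}\label{irr}
B_Q[1/p]=C_Q[1/p]=J_Q[1/p]=K_Q.
\end{equation}
The functions $b/d$ and $c/a$ are cocycles with values in $(B_Q/J_QB_Q)(a/d)$ and $(C_Q/J_QC_Q)(d/a)$.

\begin{lemma}\label{local}
For $v\in S\cup Q$, the character $\eta_v$ takes values in $\hh_Q^\times$ and is congruent to $a|_{G_v}$ modulo $J_Q$. The restriction of $b/d$ to $G_v$ is a coboundary.
\end{lemma}

\begin{proof}
Choose $\sigma\in G_v$ with $\bp(\sigma)\ne1$. By Hensel's lemma, $\rho_Q(\sigma)$ has eigenvalues $\alpha\equiv1$ and $\beta\equiv\bp(\sigma)$ in $\hh_Q$. Consider the idempotents $f=\diag(1,0)$ and $f'=(\rho_Q(\sigma)-\beta)/(\alpha-\beta)$ of $\mathcal E_Q$. They are congruent modulo the radical. So $\gamma=f'f+(1-f')(1-f)$ is a unit of $\mathcal E_Q$, and $\gamma f=f'\gamma$.

The $\beta$-eigenline of $\sigma$ is the $G_v$-stable line with quotient $\eta_v$. Hence $\gamma^{-1}\rho_Q\gamma$, which takes values in $\mathcal E_Q$, is lower triangular on $G_v$ with upper left entry $\eta_v$. Now pass to the quotient algebra $\mat{\hh_Q/J_Q}{B_Q/J_QB_Q}{0}{\hh_Q/J_Q}$. There $\rho_Q|_{G_v}$ is conjugate to $\diag(\eta_v,\psi\eta_v^{-1})$. Both assertions follow.
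\end{proof}

By Lemmas \ref{char0} and \ref{local}, all the Hecke operators and the group $\Delta_Q$ act through $\hh_Q$. Moreover, $I_\emptyset=I$, and
\begin{equation}\label{diamond}
\delta-1\in I_Q\qquad(\delta\in\Delta_Q).
\end{equation}
The character $a\bmod J_Q$ is unramified outside $Q$ and has trivial reduction. It defines a map $\Lambda_Q\to\hh_Q/J_Q$ taking $\Psi$ to $d/a$. This map is surjective, because $\hh_Q$ is generated by traces.

\begin{prop}\label{gens}
There are generators $\mathbf b=(b_1,\dots,b_h)$ of $B_Q$ and $\mathbf c=(c_1,\dots,c_{r+n})$ of $C_Q$, and matrices $\widetilde M_Q,\widetilde M'_Q$ over $\hh_Q$ congruent to $M_Q,M'_Q$ modulo $J_Q$, such that
\[
\widetilde M_Q\mathbf b=0,\qquad\widetilde M'_Q\mathbf c=0.
\]
In particular, $H\neq0$ implies $Y\ne0$.
\end{prop}

\begin{proof}
Put $W=B_Q/J_QB_Q$. By Lemma \ref{local}, the class of $b/d$ comes from $H^1_c(W(\Psi^{-1}))$. By \eqref{ker}, it gives a vector in $W^h$ killed by $M_Q$. Let $W'$ be the span of the entries of this vector. Modulo $W'$, the cocycle $b/d$ is a coboundary. It vanishes at $\iota$ and $\Psi(\iota)=-1$, so it is zero modulo $W'$. Thus $W'=W$.

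Lift the entries to a vector $\mathbf b$ over $B_Q$. They generate $B_Q$ by Nakayama's lemma. Any lift of $M_Q$ sends $\mathbf b$ into $(J_QB_Q)^h$, so it can be corrected by a matrix over $J_Q$ to kill $\mathbf b$. The argument for $c/a$ is the same. Finally, $h=0$ would give $B=0$, contradicting \eqref{irr}.
\end{proof}

\section{Extension classes}
We now choose $Q$ so that the entries of $M_Q$ and $M'_Q$ are independent to first order. To do so, we apply the Taylor--Wiles argument to a universal extension.

\begin{defn}
Let $V=H^1_c(\bp^{-1})\subset H^1(G_S,\bp^{-1})$ and $V'=H^1(G_S,\bp)$. Put
\[
N_0=\Hom(V,\F(\bp^{-1}))\oplus\Hom(V',\F(\bp)).
\]
The tautological class in $H^1(G_S,N_0)$ defines an extension. We record it together with its Tate dual:
\begin{equation}\label{N}
0\to N_0\to N\to\F\to0,\qquad 0\to\F(\omega)\to N^*\to N_0^*\to0.
\end{equation}
\end{defn}

\begin{lemma}\label{socle}
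Every nonzero $\F[G_S]$-submodule of $N^*$ contains $\F(\omega)$.
\end{lemma}

\begin{proof}
Dually, we show that a submodule $N'\subset N$ that surjects onto $\F$ is all of $N$. The tautological class vanishes in $H^1(G_S,N_0/(N'\cap N_0))$. If $N'\ne N$, this quotient of $N_0$ maps onto a character. As $\bp\ne\bp^{-1}$, the resulting map on $N_0$ is evaluation at a nonzero element of $V$ or of $V'$. It sends the tautological class to that element, a contradiction.
\end{proof}

\begin{lemma}\label{TWprimes}
Let $q=\dim H^1(G_S,N^*)$. For every $\nu$ there is an admissible set $Q$ of level $\nu$ and size $q$ such that
\[
H^1(G_S,N^*)\to\bigoplus_{v\in Q}H^1(G_v,N^*)
\]
is injective.
\end{lemma}

\begin{proof}
Let $L_\nu$ be the field cut out by $N$, $\bp$ and $\mu_{p^\nu}$. Let $L_0=F(\bp,\zeta_p)$, which has degree prime to $p$ over $F$. Then $P=\Gal(L_\nu/L_0)$ is an abelian $p$-group. The characters of $\Gal(L_0/F)$ occurring in $P\otimes\F$ are trivial or of the form $\bp^{\pm p^i}$.

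The Jordan--H\"older factors of $N^*$ are among $\omega$ and $\bp^{\pm1}\omega$, and none of these is trivial. The characters $\bp^{\pm p^i}$ are odd, so they differ from $\bp^{\pm1}\omega$. They are nontrivial on $G_{F(\zeta_p)}$, so they differ from $\omega$. Therefore $H^1(\Gal(L_\nu/F),N^*)=0$.

Let $\phi$ be a cocycle representing a nonzero class in $H^1(G_S,N^*)$. The $\F$-span of $\phi(G_{L_\nu})$ is then a nonzero submodule, so it contains $\F(\omega)$ by Lemma \ref{socle}. By Assumption \ref{ass}(2), there is $\sigma\in G_{F(\zeta_{p^\nu})}$ with $\bp(\sigma)\ne1$. The eigenvalue $1$ of $\sigma$ does not occur on $N_0^*$. Hence $\F(\omega)$ maps isomorphically to $N^*/(\sigma-1)N^*$. So we can find $\tau\in G_{L_\nu}$ with
\[
\phi(\tau\sigma)=\phi(\tau)+\phi(\sigma)\notin(\sigma-1)N^*.
\]
By Chebotarev's theorem, there are infinitely many primes $v$, admissible of level $\nu$, at which $\phi$ is nontrivial. At most $q$ such primes remove the kernel. We add admissible primes to reach size $q$.
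\end{proof}

\begin{prop}\label{generic}
Let $Q$ be as in Lemma \ref{TWprimes}. The space $\m_{\Lambda_Q}/(\lambda,\m_{\Lambda_Q}^2)$ has dimension $t=q+1-n$. The $h^2+r(r+n)$ entries of $M_Q$ and $M'_Q$ are linearly independent in it.
\end{prop}

\begin{proof}
The space is $\Gamma_Q\otimes\F$. Let $\mathcal U\subset F^\times/F^{\times p}$ consist of the classes whose valuations are all divisible by $p$. It has dimension $n-1+\dim\Cl(F)/p$. Since $H^0(N_0^*)=0$, the group $H^1(G_S,\F(\omega))$ injects into $H^1(G_S,N^*)$. So the first map is injective in the exact sequence
\[
\mathcal U\to\bigoplus_{v\in Q}k_v^\times/k_v^{\times p}\to\Gamma_Q/p\to\Cl(F)/p\to0.
\]
This gives the dimension.

A class in $H^1(N^*)$ that is trivial at $Q$ is unramified there, so it vanishes by Lemma \ref{TWprimes}. Therefore $H^1_{c'}(N^*)$ is the image of $\bigoplus_{v\in Q}H^0(G_v,N^*)$. As $H^0(G_v,N^*)=H^0(G_v,\F(\omega))$, the map $H^1_{c'}(\F(\omega))\to H^1_{c'}(N^*)$ is onto. By duality, $H^2_c(N)\to H^2_c(\F)$ is injective. So the connecting map of \eqref{N},
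\[
H^1_c(\F)\longrightarrow H^2_c(N_0)=\Hom(V,H^2_c(\bp^{-1}))\oplus\Hom(V',H^2_c(\bp)),
\]
is onto. Up to sign, this map is cup product.

The image of $H^1_c(\F)$ in $H^1(\F)$ lies in $\Hom(\Gamma_Q,\F)$. Also, $H^2_c(\bp)\to H^2(\bp)$ is onto. Indeed, for $v\in S$ the group $H^2(G_v,\bp)$ is dual to $H^0(G_v,\bar\chi^{-1})=0$. We conclude that
\begin{equation}\label{cup}
\Hom(\Gamma_Q,\F)\longrightarrow\Hom\bigl(H^1_c(\bp^{-1}),H^2_c(\bp^{-1})\bigr)\oplus\Hom\bigl(H^1(\bp),H^2(\bp)\bigr),\qquad x\mapsto x\cup(\cdot),
\end{equation}
is surjective.

An element $x\in\Hom(\Gamma_Q,\F)$ defines a map $\Lambda_Q\to\F[\epsilon]/(\epsilon^2)$, which takes $\Psi$ to $\bp(1-2\epsilon x)$. The coefficients of $\epsilon$ in the images of $M_Q$ and $M'_Q$ are the connecting homomorphisms of the corresponding first order deformations. They are cup product with $\pm2x$. By \eqref{cup}, these coefficients can be prescribed arbitrarily. This is the asserted independence.
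\end{proof}

\section{The generic ring}
Assume $h\ge1$. Let $\Lambda$ be a polynomial ring over $\O$ in $t$ variables. Arrange $h^2+r(r+n)$ of the variables into an $h\times h$ matrix $M$ and an $r\times(r+n)$ matrix $M'$. This is possible by Proposition \ref{generic}.

\begin{defn}
Let
\[
A=\Lambda[b_1,\dots,b_h,c_1,\dots,c_{r+n}]/(M\mathbf b,\,M'\mathbf c).
\]
Let $A_{i,j}$ be the part of degree $i$ in $\mathbf b$ and $j$ in $\mathbf c$, and put $A_i=\bigoplus_jA_{i+j,j}$. Let $R$ be the completion of $A_0$ at the maximal ideal generated by $\lambda$, the variables of $\Lambda$, and the $b_ic_j$. Put
\[
R_i=A_i\otimes_{A_0}R,\qquad\JJ=(b_ic_j)\subset R,\qquad\bar R=R/(\det M),\qquad\Omega=\Spec R\smallsetminus V(\JJ).
\]
\end{defn}

Since $\det M$ kills each $b_i$, we have $\det(M)\JJ=0$ and $\Omega\subset\Spec\bar R$. The quotient $R/\JJ$ is the completion of $\Lambda$. Hence
\begin{equation}\label{dims}
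\dim R/\JJ=q+2-n\le q,\qquad\dim\bar R/\JJ=q+1-n\le q-1.
\end{equation}

\begin{prop}\label{geom}
\leavevmode
\begin{enumerate}
\item $\bar R$ is a domain of dimension $q+1$, and $\Omega$ is regular.
\item $R_1$ restricts to an invertible sheaf $\LL$ on $\Omega$, and $\Gamma(\Omega,\LL^i)=R_i$ for $i\ge1$.
\item $\bar R$ is Cohen--Macaulay, with canonical module $R_n$.
\item $\Pic(\Omega)$ has no element of order two.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbb P=\mathbb P^{h-1}_\O\times\mathbb P^{r+n-1}_\O$, with homogeneous coordinates $\mathbf b$ and $\mathbf c$. Let $Z_0\subset\Spec\Lambda\times\mathbb P$ be defined by $M\mathbf b=0$ and $M'\mathbf c=0$. It is a vector bundle over $\mathbb P$. It is also a complete intersection of $h$ divisors of type $(1,0)$ and $r$ divisors of type $(0,1)$. So it is integral and smooth over $\O$, of relative dimension $t+n-2=q-1$, with canonical sheaf $\O(0,-n)$.

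Resolve $\O_{Z_0}(i,j)$ by the Koszul complex. Its terms are sums of sheaves $\O(i-i',j-j')$ with $0\le i'\le h$ and $0\le j'\le r$, placed in degree $-i'-j'$. Suppose $i\ge0$ and $j>-n$. Then a term can have higher cohomology only if $i=0$ and $i'=h$. That cohomology lies in degree $h-1$, so it contributes in negative total degree. We obtain
\begin{align}
H^s(Z_0,\O(i,j))&=0&&(s>0,\ i\ge0,\ j>-n),\label{k1}\\
H^0(Z_0,\O(i,j))&=A_{i,j}&&(i\ge1,\ j\ge0).\label{k2}
\end{align}
The same resolution shows that $\Lambda\to H^0(Z_0,\O_{Z_0})$ is onto. Its kernel is the ideal of the image of $Z_0$, namely the prime ideal $(\det M)$. Finally, fixing the point of $\Spec\Lambda$ and the class of $\mathbf b$ leaves $\mathbf c$ in a projective space of dimension at least $n-1\ge1$. As $Z_0$ is reduced, it follows that
\begin{equation}\label{k3}
H^0(Z_0,\O(i,j))=0\qquad(i\in\Z,\ j<0).
\end{equation}

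Let $Z$ be the relative spectrum of $\bigoplus_{j\ge0}\O_{Z_0}(j,j)$. It is smooth over $\O$ of relative dimension $q$. Its zero section $Z_0$ has ideal sheaf $\O(1,1)$, and its canonical sheaf is $\O(1,1-n)$. Put $\bar A=A_0/(\det M)$. The computations above give $R\Gamma(Z,\O_Z)=\bar A$. The map $Z\to\Spec\bar A$ is projective, since $Z$ is closed in $\Spec\bar A\times\mathbb P$. The functions $b_ic_j$ cut out $Z_0$. On inverting $b_ic_j$, both schemes have the coordinate ring generated over $\Lambda$ by $\mathbf b/b_i$, $\mathbf c/c_j$ and $(b_ic_j)^{\pm1}$, with the same relations. So the map is an isomorphism away from $Z_0$.

Let $\hat Z$ and $\hat Z_0$ be the base changes to $R$. They are regular, because $A_0$ is excellent. They are connected, because they are proper over $R$ with closed fibre $\mathbb P_\F$. We have $\Gamma(\hat Z,\O_{\hat Z})=\bar R$ and $\Omega=\hat Z\smallsetminus\hat Z_0$. This proves (1).

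The sheaf $\LL$ is the restriction of $\O(1,0)$. By \eqref{k2} and \eqref{k3},
\[
\Gamma(Z\smallsetminus Z_0,\O(i,0))=\bigoplus_{j\in\Z}H^0(Z_0,\O(i+j,j))=A_i\qquad(i\geq1).
\]
Flat base change gives (2).

By Grothendieck duality, $R\Gamma(Z,\O(1,1-n))$ is a dualizing complex for $\bar A$. By \eqref{k1}--\eqref{k3}, it is the module $A_n$ in a single degree. This gives (3).

For (4), let $\NN$ be an invertible sheaf on $\Omega$ with trivial square, and extend it to $\hat Z$. As $\hat Z_0$ is a prime divisor, $\NN^2\cong\O(s,s)$ for some $s$. Restricting to a line in $\mathbb P_\F^{r+n-1}$ shows that $s$ is even. Changing the extension, we may assume $s=0$. Then $\NN$ comes from $H^1_{\text{\'et}}(\hat Z,\mu_2)$. By proper base change, this group is $H^1_{\text{\'et}}(\mathbb P_\F,\mu_2)=\F^\times/\F^{\times2}$. All these classes come from $\O^\times$, so $\NN$ is trivial.
\end{proof}

\section{The module $H$}
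By Propositions \ref{exist} and \ref{gens}, $H\ne0$ if and only if $Y\ne0$. If both vanish there is nothing to prove, so we assume both are nonzero.

\subsection{Patching}
Let $S_\infty=\O[[y_1,\dots,y_q]]$ and $\mathfrak a=(y_1,\dots,y_q)$.

\begin{prop}\label{patch}
There are local $\O$-algebra maps $S_\infty\to R$, $\varphi:R\to\hh$ and $\varepsilon:R\to\O$, and an $R$-module $H_\infty$, with the following properties.
\begin{enumerate}
\item $\varepsilon$ kills $\JJ$ and $\mathfrak a$, and $\Coker({}^t\varepsilon(M))\cong Y$.
\item $\varphi$ is onto, and $\varphi(\ker\varepsilon)=I$. Its restriction to $A_0$ extends to a ring map $A\to K$ taking $\mathbf b$ and $\mathbf c$ to generators of $B$ and $C$.
\item $H_\infty$ is finite free over $S_\infty$, and $H_\infty/\mathfrak aH_\infty\cong H$, where $R$ acts on $H$ through $\varphi$.
\item $H_\infty\cong\Hom_{S_\infty}(H_\infty,S_\infty)$ as $R$-modules.
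\item If $e=1$, then $H_\infty=H_\infty^+\oplus H_\infty^-$, and there are $R$-linear maps
\[
R_1\otimes H_\infty^-\to H_\infty^+,\qquad R_{-1}\otimes H_\infty^+\to H_\infty^-.
\]
Both composites are given by the product $R_1\otimes R_{-1}\to R$. Modulo $\mathfrak a$, these data are the eigenspaces of $\iota$ and the actions of $B,C\subset\mathcal E$ on $H$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $\nu$, choose $Q=Q_\nu$ as in Lemma \ref{TWprimes}. By Proposition \ref{generic}, there is a surjection $R/\JJ\to\Lambda_Q$ taking $M,M'$ to $M_Q,M'_Q$. Let $\varepsilon_\nu:R\to\O$ be induced by this map and the augmentation.

Define $A\to K_Q$ by sending $M,M',\mathbf b,\mathbf c$ to the elements of Proposition \ref{gens}. Send the other variables to lifts of their images in $\hh_Q/J_Q$. This induces a map $R\to\hh_Q$. It is onto modulo $J_Q$, and the $b_ic_j$ generate $J_Q$, so it is onto. By \eqref{IQ}, it maps $\ker\varepsilon_\nu$ onto $I_Q$. Let $\varphi_\nu$ be its composite with $\hh_Q\to\hh$.

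Map $S_\infty$ onto $\O[\Delta_Q]$ by $y_i\mapsto\delta_i-1$, where the $\delta_i$ generate the cyclic factors. By \eqref{diamond}, we can lift $S_\infty\to\hh_Q$ to a map $S_\infty\to R$ that sends $\mathfrak a$ into $\ker\varepsilon_\nu$.

Choose an $\O[\Delta_Q]$-basis of $H_Q$ lifting a fixed basis of $H$. Write the action of $R$ and the pairing of Proposition \ref{free} as matrices in this basis. If $e=1$, then $\mathcal E_Q$ acts on $H_Q$, and we also record the matrices of $\iota$, $b_i$ and $c_j$.

By compactness, we may pass to a subsequence along which all these data converge. That is, the matrices are eventually constant modulo each open ideal of $S_\infty$, and the maps $\varphi_\nu$, $\varepsilon_\nu$, $S_\infty\to R$ and the images of $\mathbf b,\mathbf c$ in $B,C$ converge. The limit matrices define $H_\infty$ and give (3)--(5).

For every $\nu$, the cokernel of ${}^t\varepsilon_\nu(M)$ is the finite module $Y$, by \eqref{coker}. This persists in the limit, which gives (1). By Nakayama's lemma, a limit of generating tuples of a finitely generated $\hh$-module again generates it. Apply this to $B$, $C$, $\m$ and $I$. For $I$, use the images of the $b_ic_j$ and of the $x-\varepsilon_\nu(x)$, where $x$ runs over the variables of $\Lambda$. This gives (2).
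\end{proof}

Since $\hh$ acts faithfully on $H$, the map $\varphi$ kills $\mathfrak a$. Hence
\begin{equation}\label{special}
H=H_\infty\otimes_{R,\varphi}\hh,\qquad H/IH=H_\infty\otimes_{R,\varepsilon}\O.
\end{equation}

\subsection{Computation of $H_\infty$}
\begin{prop}\label{Hinf}
If $e=0$, then $H_\infty\cong R_m$. If $e=1$, then $H_\infty^+\cong R_{m+1}$ and $H^-_\infty\cong R_m$, with $R_{\pm1}$ acting by multiplication.
\end{prop}

\begin{proof}
The $R$-module $H_\infty$ has depth $q+1$, so its associated primes have dimension at least $q+1$. By \eqref{dims} and Proposition \ref{geom}(1), its only associated prime is the generic point of $\Spec\bar R$. As $\det(M)\JJ=0$, it is a torsion-free maximal Cohen--Macaulay $\bar R$-module. In particular, $\bar R$ is finite over $S_\infty$.

Let $\NN$ be the restriction of $H_\infty$ to $\Omega$. It is locally free, because $\Omega$ is regular. The complement of $\Omega$ in $\Spec\bar R$ has codimension at least two, so
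\[
H_\infty=\Gamma(\Omega,\NN).
\]
By \eqref{irr}, $\varphi$ maps $\Spec K$ into $\Omega$. By \eqref{special} and Lemma \ref{char0}, $\NN$ has rank $2^e$ at these points. Since $\Omega$ is connected, this is its rank everywhere. If $e=1$, its summands $\NN^\pm$ have rank one for the same reason.

The canonical module of $\bar R$ is $\Hom_{S_\infty}(\bar R,S_\infty)$. So Proposition \ref{patch}(4) and Proposition \ref{geom}(3) give $H_\infty\cong\Hom_{\bar R}(H_\infty,R_n)$. On $\Omega$, this reads
\begin{equation}\label{dual}
\NN\cong\NN^\vee\otimes\LL^n.
\end{equation}
If $e=0$, then $\NN^2\cong\LL^{2m}$. Proposition \ref{geom}(4) gives $\NN\cong\LL^m$, and taking sections gives $H_\infty\cong R_m$.

Suppose $e=1$. The image of $\LL\otimes\NN^-\to\NN^+$ contains $\JJ\NN^+=\NN^+$, so this map is an isomorphism. Taking determinants in \eqref{dual}, we find
\[
(\NN^-)^4\cong\LL^{2n-2}=\LL^{4m}.
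\]
Thus $\NN^-\cong\LL^m$. This identifies $\NN^+$ with $\LL^{m+1}$ in such a way that $R_1$ acts by multiplication. By Proposition \ref{patch}(5), so does $R_{-1}$. Now take sections.
\end{proof}

\subsection{Computation of $H$ and $H/IH$}
\begin{proof}[Proof of Theorems \ref{A} and \ref{B}, and of Corollary \ref{C}]
Let $i=m$ if $e=0$, and let $i\in\{m,m+1\}$ if $e=1$. Proposition \ref{patch}(2) gives a surjection $R_i\otimes_{R,\varphi}\hh\to B^i$. By Proposition \ref{Hinf} and \eqref{special}, the source is $H$ or $H^\pm$. So it is $\O$-free, of the same rank as $\hh$. The target has this rank too, by \eqref{irr}. Hence the surjection is an isomorphism.

This identifies $H$ with $B^m$, or with $B^{m+1}\oplus B^m$. In the second case, the identification respects $\hh$, $\iota$, $\mathbf b$ and $\mathbf c$. These generate $\mathcal E$, so it is Galois equivariant.

Next, $A_i/(b_jc_l)A_i=A_{i,0}=\Sym^i_\Lambda\Coker({}^tM)$. By \eqref{special} and Proposition \ref{patch}(1),
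\[
B^i/IB^i\cong R_i\otimes_{R,\varepsilon}\O\cong\Sym^iY.
\]
To make this canonical, apply \eqref{univ} to the cocycle $b/d$. We get a map $Y\to B/IB$. It takes $u(g)$ to $\psi(g)^{-1}b(g)$, since both cocycles vanish at $\iota$. So it is onto, and it induces a surjection $\Sym^iY\to B^i/IB^i$. The two sides have the same finite order, so this surjection is an isomorphism.

For $e=1$, we have $CB^{m+1}=JB^m\subset IB^m$. Moreover $a\equiv1$ and $d\equiv\psi$ modulo $I$. This gives the stated Galois action. The uniqueness assertion follows from Lemma \ref{hecke} below, since the $K[G_S]$-endomorphisms of $K^2$ are scalars. Theorem \ref{A} is the case $n=2$, and Corollary \ref{C} follows by reduction modulo $\lambda$.
\end{proof}

\begin{lemma}\label{hecke}
We have $\hh=\bar R/\mathfrak a\bar R$ and $\Hom_\O(\hh,\O)\cong B^n$. For $1\le i\le n$, we have $\End_\hh(B^i)=\hh$.
\end{lemma}

\begin{proof}
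As $\bar R$ is Cohen--Macaulay, it is free over $S_\infty$. Thus $\bar R/\mathfrak a\bar R$ is $\O$-free, and it surjects onto $\hh$. The module $H_\infty$ has full support on $\Spec\bar R$. So every point of $\Spec(\bar R/\mathfrak a\bar R)[1/p]$ lies in the support of $H$, and hence in $\Omega$. There $H_\infty$ is locally free. Therefore $\bar R/\mathfrak a\bar R$ acts faithfully on $H$, and it equals $\hh$.

It follows that $\Hom_\O(\hh,\O)\cong R_n\otimes_{R,\varphi}\hh$. This module surjects onto $B^n$, and comparing ranks shows that it is $B^n$. If $z\in K$ preserves $B^i$, then it preserves $B^n$. So $z\in\End_\hh(\Hom_\O(\hh,\O))=\hh$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
By Lemma \ref{hecke}, $\hh/I=\bar R\otimes_{R,\varepsilon}\O=\O/\det\varepsilon(M)$. This has order $\#Y$.

Suppose $n=2m$. Taking Fourier coefficients identifies the $\m$-part of the cusp forms with $\Hom_\O(\hh,\O)$. The theta series of $x,y\in H$ corresponds to $T\mapsto(Tx,y)$, with the pairing of Proposition \ref{free}. Under our identifications, this is a pairing $B^m\times B^m\to B^n$ of the form $(x,y)\mapsto zxy$, with $z\in K^\times$. Since $zB^n\subset B^n$, we have $z\in\hh$. Perfectness says that $zB^m=\Hom_\hh(B^m,B^n)$, which contains $B^m$. So $z^{-1}\in\End_\hh(B^m)=\hh$. Thus $z$ is a unit, and the values of the pairing span $B^n$.
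\end{proof}

\end{document}
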